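\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wid}{wid}
\DeclareMathOperator{\inj}{inj}

\title{Sharp Vertex Bounds for Geodesic Nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an \emph{a priori} interior bound for the number of singular points of a stationary integral $1$-varifold in a Riemannian manifold of any dimension. The bound is exponential in the mass, and we show that this growth is optimal. In particular, the largest number of vertices of a Euclidean geodesic net with $n$ boundary edges is $2^{\Theta(n)}$. This answers questions of Gromov and Becker-Kahn in all dimensions. As a corollary, the densities of stationary integral $2$-varifolds form a discrete set.
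\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the singular set of geodesic nets, that is, of stationary integral $1$-varifolds, in manifolds of arbitrary dimension. By a theorem of Allard and Almgren \cite{AA}, such a varifold is a locally finite union of geodesic segments with integer multiplicities. Its singular points are the vertices at which three or more segments meet. We show that their number is controlled by the mass.

\begin{thm}\label{thm:main}
Let $X$ be a complete Riemannian manifold of dimension $d\geq2$ with $|\sec|\leq1$ and $\inj\geq1$. Suppose $V$ is a stationary integral $1$-varifold in a ball $B_1\subset X$ with $|V|(B_1)\leq\Lambda$. Then
\begin{equation}
\#\big(\sing(V)\cap B_{1/2}\big)\leq C^{\,d+\Lambda},
\end{equation}
where $C$ is an absolute constant.
\end{thm}

In Euclidean space the dimension drops out, and we determine the order of growth. For a finite net $\Gamma$ with boundary $\partial\Gamma$, let $\mathbf f(z)$ be the sum, with multiplicity, of the unit tangents of the edges leaving $z$. Thus $\mathbf f=0$ away from $\partial\Gamma$. Set
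\begin{equation}\label{eq:n}
n(\Gamma):=\sum_{z\in\partial\Gamma}\max\{1,|\mathbf f(z)|\}.
\end{equation}
If each boundary point is the end of a single edge of multiplicity one, then $n(\Gamma)$ is the number of boundary edges.

\begin{thm}\label{thm:euclid}
Let $N_d(n)$ be the supremum of the number of vertices of a geodesic net $\Gamma\subset\R^d$ with $n(\Gamma)\leq n$. There is an absolute constant $C$ such that, for all $d\geq2$ and $n\geq1$,
\begin{equation}
2^{\lfloor n/76\rfloor}-1\leq N_d(n)\leq C^{\,n}.
\end{equation}
The lower bound holds already for planar nets whose edges have multiplicity one and whose boundary points have degree one.
\end{thm}

Shrinking these examples and extending their boundary edges to rays shows that the exponential dependence on $\Lambda$ in Theorem~\ref{thm:main} is necessary. Since tangent cones of stationary $2$-varifolds are cones over nets, we also obtain information in higher dimensions.

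\begin{cor}\label{cor:discrete}
\begin{itemize}
\item[(i)] In a closed real-analytic Riemannian manifold, the lengths of geodesic nets without boundary form a closed discrete subset of $\R$.
\item[(ii)] There is a closed discrete set $\mathcal D\subset[1,\infty)$ with the following property. If $V$ is a stationary integral $k$-varifold in an open subset of any Euclidean space and $k\geq2$, then the density of $V$ lies in $\mathcal D$ at every point of its support outside a set of Hausdorff dimension at most $k-3$. For $k=2$ there are no exceptional points.
\end{itemize}
\end{cor}

Gromov \cite{Gromov} asked whether the number of vertices of a Euclidean net is bounded in terms of its boundary. In the formulation of Nabutovsky and Parsch \cite{NP}, the bound should depend only on the number of boundary points and on the total imbalance $\sum|\mathbf f(z)|$. They show that the number of boundary points alone does not suffice. The same survey records a question of Becker-Kahn: on a closed Riemannian manifold, is the number of vertices of a net bounded in terms of its length? Theorem~\ref{thm:euclid} answers the first question. Theorem~\ref{thm:main}, after a rescaling and a covering, answers the second with the bound $e^{C(X)L}$ for nets of length $L$.

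The earlier results known to us concern nets in two-dimensional spaces. Memarian \cite{Memarian} studied planar nets whose vertices have degree three or four, and Parsch \cite{Parsch} treated three boundary points. The closest work is that of Frolov \cite{Frolov}, who answered both questions for surfaces, with the bound $(25n)^{2n^2}$ in the plane. We know of no earlier general bound for $d\geq3$, and of no earlier superpolynomial lower bound in any dimension.

Our method comes from Lihn's proof \cite{Lihn} of $L^2$ curvature bounds for area-minimizing currents modulo $2$, which gives finitely many topological types of such surfaces with bounded area. Lihn's idea is that the monotonicity formula controls the normal part of the dilation field about a point. These Jacobi fields, taken about several points, control the whole geometry, and the control can be summed over an unbounded number of scales. That argument uses multiplicity one away from the singular set, whereas for nets the entire difficulty lies near a geodesic of high multiplicity. Our main contribution, Theorem~\ref{thm:bundle}, shows that the dilation fields about two well-chosen points force such a region to fall apart into regions of lower multiplicity.

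Several other ingredients have precedents in the study of colliding particles. The small-angle limit of our monotone quantity is the quantity $\sum|x_i-tv_i|^2$ used by Illner \cite{Illner}. Induction on non-interacting clusters appears in the work of Vaserstein \cite{Vaserstein}. The interaction estimate in Appendix~\ref{app} is a version of Glimm's functional \cite{Glimm} and of Serre's estimates \cite{Serre}. The period halving in our examples was suggested by the hard ball systems of Burago and Ivanov \cite{BI}.

\subsection{Sketch of the Proof}
We describe the argument in $\R^d$. The first step is to cover the vertices by a controlled number of \emph{bundles} (Theorem~\ref{thm:decomp}). A bundle consists of $Q$ strands which are graphs over a common time axis, and which may change direction when they meet. It then suffices to show that a bundle has at most $A^Q$ vertices.

Let $w(s)$ be the width of the bundle at time $s$, measured in $\ell^2$. Take a central point $q$ of the slice at time $s_q$, put $r=|x-q|$, and let $Z_q=(x-q)^\perp$ be the dilation Jacobi field along the strands. The quantity $\sum_i r_i^2(1-\dot r_i)$ is $r^2$ times the density drop which has yet to occur. It is unchanged at the vertices and decreases along the edges. Therefore
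\begin{equation}\label{eq:intro}
\sum_{i=1}^Q|Z_q|^2(x_i(s))\leq Cw(s_q)^2\qquad\text{at every time }s.
\end{equation}
Seen from $q$, the strands thus move with angular speed at most $Cw(s_q)/(s-s_q)^2$. This is summable over all scales.

We first place $q$ at a time when the width takes its minimum value $w_0$. Once the width has grown to $100w_0$, all of the remaining angular motion is smaller than the angular width. The growth may take arbitrarily long, and for this stretch we use a second center at the time when it is completed. In this way the time axis is divided into at most six intervals, on each of which the total motion is at most a constant times the width.

On such an interval the strands cannot interact too often. We cover it by windows in which the bundle splits into non-interacting groups of at most $Q-m$ strands, using at most $Cm^5$ windows for each $m\geq1$. Induction on $Q$ closes because $\sum_m m^6A^{-m}$ is small when $A$ is large.

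\section{Preliminaries}

Throughout, $X$ is as in Theorem~\ref{thm:main}, and $C$ denotes an absolute constant which may change from line to line.

\subsection{Nets, Height Functions}

\begin{defn}[Geodesic Net]
A \emph{geodesic net} is a finite embedded graph $\Gamma\subset X$ whose edges are geodesic segments with positive integer multiplicities $\theta$, together with a set $\partial\Gamma$ of endpoints of edges, such that
\[
\mathbf f(z):=\sum\theta\,v=0\qquad\text{at every endpoint }z\notin\partial\Gamma.
\]
The sum runs over the unit tangents $v$ of the edges leaving $z$. A \emph{vertex} is a point of $\Gamma\setminus\partial\Gamma$ with at least three edges. We define $n(\Gamma)$ by \eqref{eq:n}.
\end{defn}

Integrals over $\Gamma$ are taken with respect to arclength and with multiplicity. A dot denotes a derivative with respect to arclength. For a smooth vector field $Y$, integration along the edges gives
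\begin{equation}\label{eq:firstvar}
\int_\Gamma\langle\nabla_vY,v\rangle=-\sum_{z\in\partial\Gamma}\langle Y(z),\mathbf f(z)\rangle .
\end{equation}

Let $r=\dist(\cdot,q)$. For $0<r(x)<1$, let $\xi_q(x)=\exp_q^{-1}(x)/r(x)$ be the direction of $x$ as seen from $q$. If $v^\perp$ is the part of $v\in T_xX$ orthogonal to $\nabla r$, the Hessian and Rauch comparison theorems give
\begin{equation}\label{eq:comparison}
\cot r\,|v^\perp|^2\leq\nabla^2r(v,v)\leq\coth r\,|v^\perp|^2,\qquad
\frac{|v^\perp|}{\sinh r}\leq|d\xi_q(v)|\leq\frac{|v^\perp|}{\sin r}.
\end{equation}

Fix $p\in X$ and set
\[
\rho:=\frac1{100d},\qquad B:=\overline B_\rho(p).
\]
The ball $B$ is convex and has diameter at most $1/100$. For a unit vector $e\in T_pX$ we call
\[
u_e:=\dist\big(\cdot,\exp_p(-e/2)\big)
\]
a \emph{height function}. On $B$ it satisfies
\begin{equation}\label{eq:height}
|\nabla u_e|=1,\qquad|\nabla^2u_e|\leq3,\qquad|\nabla u_e(x)-P_xe|\leq3\rho,
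\end{equation}
where $P_x$ is parallel transport along the geodesic from $p$ to $x$.

\begin{lem}\label{lem:basic}
Let $\Gamma\subset B$ be a geodesic net with $n(\Gamma)\leq n$. Then $\Gamma$ has length at most $n$, and the total multiplicity of the edges at any vertex is at most $n$. Moreover, for every height function $u$ and every smooth function $\chi$,
\begin{equation}\label{eq:parts}
\Big|\int_\Gamma\dot\chi\,\dot u\Big|\leq4n\sup_B|\chi|.
\end{equation}
\end{lem}
\begin{proof}
For $r=\dist(\cdot,p)$, the Hessian of $r^2/2$ is at least $1/2$ on $B$. Thus \eqref{eq:firstvar} with $Y=r\nabla r$ bounds the length by $2\rho n\leq n$. Next let $r$ be the distance from a vertex $z$, and apply \eqref{eq:firstvar} to $Y=\nabla r$ outside a small ball about $z$. Since $r$ is convex on $B$, the total multiplicity at $z$ is at most $n$. Finally, $Y=\chi\nabla u$ gives \eqref{eq:parts}, by \eqref{eq:height} and the length bound.
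\end{proof}

\subsection{Bundle Decomposition}

\begin{defn}[Bundle]\label{def:bundle}
Let $t$ be a height function and let $a<b$. A \emph{bundle of weight $Q$} over $[a,b]$ is a family of piecewise geodesic curves $x_1,\dots,x_Q:[a,b]\to B$, called \emph{strands}, with $t(x_i(s))=s$ and such that:
\begin{itemize}
\item[(b1)] $\dot t\geq9/10$ along every strand;
\item[(b2)] at every point $z$ with $a<t(z)<b$, the sum of the unit tangents of the strands arriving at $z$ equals the sum of the unit tangents of the strands leaving $z$.
\end{itemize}
The \emph{nodes} of the bundle are the points $x_i(a)$ and $x_i(b)$, together with the points at which the arriving and leaving unit tangents are not all equal.
\end{defn}

Different strands are allowed to overlap. If we restrict to a subinterval, and to a group of strands which do not meet the others over that subinterval, we again obtain a bundle.

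The following theorem reduces our problem to bundles. It is proved in Appendix~\ref{app}.

\begin{thm}[Bundle Decomposition]\label{thm:decomp}
Let $\Gamma\subset B$ be a geodesic net with $n(\Gamma)\leq n$, where $n\geq2$. There is a collection of at most $C^dn^4$ bundles, each of weight at most $5n$, such that every vertex of $\Gamma$ is a node of one of them.
\end{thm}

\section{Bundle Estimate}

The main estimate of the paper is the following.

\begin{thm}\label{thm:bundle}
There is an absolute constant $A$ such that a bundle of weight $Q$ has at most $A^Q$ nodes.
\end{thm}

The proof has three parts. Lemma~\ref{lem:split} is a statement about points moving in a metric space: they split into groups if their motion is bounded in terms of their width. In Section~\ref{subsec:jacobi} we use the dilation fields to control the motion of the strands. Proposition~\ref{prop:windows} combines the two, and Theorem~\ref{thm:bundle} then follows by induction.

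\subsection{Splitting of Clusters}

The \emph{width} of a $Q$-tuple $\xi=(\xi_1,\dots,\xi_Q)$ in a metric space $Y$ is
\[
\wid(\xi):=\inf_{z\in Y}\Big(\sum_i\dist(\xi_i,z)^2\Big)^{1/2}.
\]
It is $1$-Lipschitz for the $\ell^2$ product metric on $Y^Q$. If $\xi_j$ is a point of the tuple nearest to $z$, then $\dist(\xi_i,\xi_j)\leq2\dist(\xi_i,z)$ for all $i$. Hence there is always an index $j$ with
\begin{equation}\label{eq:center}
\Big(\sum_i\dist(\xi_i,\xi_j)^2\Big)^{1/2}\leq2\wid(\xi).
\end{equation}
We call such a point $\xi_j$ a \emph{center} of the tuple.

Given $Q$ curves and an integer $1\leq m\leq Q-1$, we say that a nondegenerate closed interval $J$ is an \emph{$m$-window} if the curves can be divided into groups, each with at most $Q-m$ members, so that curves in different groups never coincide at a time in $J$.

\begin{lem}\label{lem:split}
Let $Q\geq2$ and $L,\omega>0$. Let $\xi_1,\dots,\xi_Q:[0,L]\to Y$ be $\omega$-Lipschitz curves whose width is at least $\omega$ at all times. Then $[0,L]$ can be covered by windows, using at most $(20L+1)m^5$ $m$-windows for each $1\leq m\leq Q-1$.
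\end{lem}
\begin{proof}
Rescale $Y$ so that $\omega=1$, and set $\delta_m=1/(10m^5)$. At a fixed time, a \emph{$\delta$-cluster} is a class of the equivalence relation on indices generated by $\dist(\xi_i,\xi_j)\leq\delta$.

We claim that at each time there is $1\leq m\leq Q-1$ for which every $\delta_m$-cluster has at most $Q-m$ members. Suppose not. Then for each such $m$ there is a $\delta_m$-cluster $G_m$ with at least $Q-m+1$ members. In particular, $G_1$ contains every index. Put $M=\lceil Q/2\rceil\leq Q-1$.

For $m<M$ we have $|G_m|+|G_{m+1}|>Q$, so these two clusters intersect, and hence $G_{m+1}\subset G_m$. The set $G_m\setminus G_{m+1}$ has at most $m$ members. Each of them is joined to $G_{m+1}$ by a chain of at most $m$ steps of length at most $\delta_m$. The last cluster $G_M$ has at most $2M$ members and diameter at most $2M\delta_M$. Fixing a point $z$ of $G_M$, we obtain
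\[
\wid(\xi)\leq\sum_i\dist(\xi_i,z)\leq\sum_{m\geq1}2m\sum_{k\geq m}2k\delta_k\leq4\sum_{k\geq1}k^3\delta_k<1.
\]
This contradiction proves the claim.

Label each time by an integer $m$ given by the claim. For each $m$, divide $[0,L]$ into $\lceil20Lm^5\rceil$ equal closed intervals, and keep those which contain a time with label $m$. At that time, curves in different $\delta_m$-clusters are more than $\delta_m$ apart. Each curve moves by at most $\delta_m/2$ within the interval, so the interval is an $m$-window. The intervals which we kept cover $[0,L]$.
\end{proof}

\subsection{Jacobi Fields}\label{subsec:jacobi}

Fix a bundle $x=(x_1,\dots,x_Q)$ over $[a,b]$, and let $w(s)=\wid(x(s))$, computed in $X$. Fix $s_q\in[a,b]$ and a center $q$ of $x(s_q)$. Write $r=\dist(\cdot,q)$ and $w_q=w(s_q)$. Along the strands, let $Z_q$ be the component of $\sin r\,\nabla r$ normal to the strand, so that
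\[
|Z_q|^2=\sin^2r\,(1-\dot r^2).
\]
This is the Riemannian substitute for the Jacobi field $(x-q)^\perp$ generated by dilations about $q$.

\begin{lem}\label{lem:jacobi}
For all but finitely many $s\in[a,b]$,
\begin{equation}\label{eq:Z}
\sum_{i=1}^Q|Z_q|^2(x_i(s))\leq16w_q^2.
\end{equation}
\end{lem}
\begin{proof}
We treat $s>s_q$. The other case is the same, with the orientation of the strands reversed. Set
\[
k:=\sin^2r\,(1-\dot r),\qquad K(s):=\sum_ik(x_i(s)).
\]
Along a geodesic, \eqref{eq:comparison} gives $\ddot r\geq\cot r\,(1-\dot r^2)$. Hence
\[
\dot k\leq\sin r\cos r\,(1-\dot r)\big(2\dot r-(1+\dot r)\big)=-\sin r\cos r\,(1-\dot r)^2\leq0.
\]
At a point $z$ where strands change direction, they all have the same value of $r$, and the sum of their values of $\dot r$ is unchanged by (b2). Thus $K$ has no jumps and is nonincreasing. By \eqref{eq:center},
\[
K(s)\leq2\sum_i\dist(x_i(s_q),q)^2\leq8w_q^2.
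\]
Since $|Z_q|^2=(1+\dot r)k\leq2k$, the lemma follows.
\end{proof}

We now view the bundle from $q$. For $s\neq s_q$ put $\xi_i(s)=\xi_q(x_i(s))$. These are curves in the unit sphere of $T_qX$, which we equip with the angular distance $\angle$.

\begin{lem}\label{lem:angular}
For all but finitely many $s$,
\begin{equation}\label{eq:speed}
\Big(\sum_i\Big|\frac{d\xi_i}{ds}\Big|^2\Big)^{1/2}\leq\frac{5w_q}{(s-s_q)^2}.
\end{equation}
Moreover, if $s\neq s_q$ and $|s-s_q|\geq100w_q$, then
\begin{equation}\label{eq:angwidth}
\wid(\xi(s))\geq\frac{w(s)}{8|s-s_q|}.
\end{equation}
\end{lem}
\begin{proof}
Put $\tau=|s-s_q|$. Since $t$ is $1$-Lipschitz, $\tau\leq r(x_i(s))\leq1/100$. By \eqref{eq:comparison} and (b1),
\[
\Big|\frac{d\xi_i}{ds}\Big|\leq\frac{10}{9}\,\frac{|Z_q|}{\sin^2r}.
\]
Thus \eqref{eq:speed} follows from \eqref{eq:Z}.

Now suppose $\tau\geq100w_q$. Following the strand from time $s_q$, we find
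\[
r(x_i(s))\leq2w_q+\tfrac{10}9\tau\leq1.14\,\tau.
\]
So the mean slope of $t$ along the geodesic from $q$ to $x_i(s)$ is at least $0.87$ in absolute value. By \eqref{eq:height} this slope varies by at most $0.03$. In particular, $t$ is monotone along this geodesic, with slope at least $1/2$ in absolute value.

Let $y=x_i(s)$ and $y'=x_j(s)$, labeled so that $r(y)\leq r(y')$. Let $y''$ be the point of the geodesic from $q$ to $y'$ with $r(y'')=r(y)$. By \eqref{eq:comparison},
\[
\dist(y,y'')\leq\sinh r(y)\,\angle(\xi_i,\xi_j)\leq1.2\,\tau\,\angle(\xi_i,\xi_j).
\]
Since $t(y)=t(y')$, the slope bound gives
\[
\dist(y'',y')\leq2|t(y'')-t(y)|\leq2\dist(y,y'').
\]
Therefore $\dist(x_i(s),x_j(s))\leq4\tau\,\angle(\xi_i,\xi_j)$ for all $i,j$. Taking $\xi_j$ to be a center of $\xi(s)$ and using \eqref{eq:center}, we obtain $w(s)\leq8\tau\wid(\xi(s))$.
\end{proof}

\subsection{Window Decomposition}

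\begin{prop}\label{prop:windows}
Suppose a bundle of weight $Q\geq2$ over $[a,b]$ has $w_0:=\min_{[a,b]}w>0$. Then $[a,b]$ can be covered by windows for the strands, using at most $Cm^5$ $m$-windows for each $1\leq m\leq Q-1$.
\end{prop}
\begin{proof}
Choose $s_0$ with $w(s_0)=w_0$. We cover $[s_0,b]$, and $[a,s_0]$ is treated in the same way. Degenerate intervals are ignored. Strands which meet have the same direction as seen from any center, so a window for the curves $\xi_i$ is also a window for the strands.

Let $s_1$ be the first time in $[s_0+100w_0,b]$ at which $w\geq100w_0$. If there is no such time, let $s_1=b$. Put $\ell=s_1-s_0$.

\smallskip
\emph{The outer interval $[s_1,b]$.} Suppose $s_1<b$, so that $\ell\geq100w_0$ and $w(s_1)\geq100w_0$. Take $q$ to be a center at time $s_0$. By \eqref{eq:angwidth},
\[
\wid(\xi(s_1))\geq12\,w_0/\ell.
\]
By \eqref{eq:speed}, the total $\ell^2$ length of the path $\xi$ after time $s_1$ is at most
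\[
\int_{s_1}^\infty\frac{5w_0}{(s-s_0)^2}\,ds=\frac{5w_0}\ell .
\]
Hence $\wid(\xi(s))\geq\omega:=7w_0/\ell$ on all of $[s_1,b]$. In the parameter
\[
\sigma=\frac57\Big(1-\frac{\ell}{s-s_0}\Big)\in[0,1]
\]
the curves $\xi_i$ are $\omega$-Lipschitz. So Lemma~\ref{lem:split} applies with $L\leq1$.

\smallskip
\emph{The inner interval $[s_0,s_1]$, when $\ell\leq2\cdot10^4w_0$.} The strands have speed at most $10/9$ and width at least $w_0$. After a linear change of parameter, Lemma~\ref{lem:split} applies to the strands themselves, with $\omega=w_0$ and $L\leq3\cdot10^4$.

\smallskip
\emph{The inner interval $[s_0,s_1]$, when $\ell>2\cdot10^4w_0$.} Now $s_1>s_0+100w_0$, so $w(s_1)\leq100w_0$ by continuity. On each half of $[s_0,s_1]$, take $q$ to be a center at the opposite endpoint. On that half,
\[
w_q\leq100w_0,\qquad100w_q\leq\ell/2\leq|s-s_q|\leq\ell.
\]
By Lemma~\ref{lem:angular}, the curves $\xi_i$ have width at least $\omega:=w_0/(8\ell)$ and speed at most $2000w_0/\ell^2$. The half has length $\ell/2$, so Lemma~\ref{lem:split} applies with $L=8000$.

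\smallskip
In total we have used Lemma~\ref{lem:split} at most six times, each time with $L\leq3\cdot10^4$. This proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bundle}}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
We argue by induction on $Q$, with $A\geq3$ to be chosen.

Suppose first that $w(s_q)=0$ for some $s_q$. This is always the case when $Q=1$. Then all the strands pass through one point $q$, and $Z_q=0$ by Lemma~\ref{lem:jacobi}. Away from $q$ the strands are therefore tangent to $\nabla r$, and by (b1) those through a given point all have the same unit tangent. So there are at most $2Q+1\leq A^Q$ nodes.

Otherwise $Q\geq2$ and Proposition~\ref{prop:windows} applies. Over an $m$-window, the bundle splits into bundles of weights $Q_\nu\leq Q-m$ with $\sum_\nu Q_\nu=Q$. Every node of the original bundle over this window is a node of one of them. The function $x\mapsto A^x/x$ is increasing for $x\geq1$. By induction, the number of nodes over the window is therefore at most
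\[
\sum_\nu A^{Q_\nu}\leq\frac{Q}{Q-m}\,A^{Q-m}\leq(m+1)A^{Q-m}.
\]
Summing over all windows, the number of nodes is at most
\[
A^Q\sum_{m\geq1}Cm^5(m+1)A^{-m}.
\]
The constant $C$ does not depend on $A$. We fix $A$ so large that the sum is at most $1$.
\end{proof}

\section{Proof of Main Theorems}

Theorems~\ref{thm:decomp} and~\ref{thm:bundle} show that a geodesic net $\Gamma\subset B$ with $n(\Gamma)\leq n$, $n\geq2$, satisfies
\begin{equation}\label{eq:local}
\#\{\text{vertices of }\Gamma\}\leq C^dn^4A^{5n}\leq C^{\,d+n}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p\in\operatorname{spt}V\cap B_{1/2}$ and $r=\dist(\cdot,p)$. The monotonicity formula says that
\[
R\longmapsto\frac1{\sin R}\int_{B_R(p)}\cos r\,d|V|
\]
is nondecreasing for $R\leq1/2$. Consequently
\begin{equation}\label{eq:ahlfors}
C^{-1}R\leq|V|(B_R(p))\leq C\Lambda R\qquad\text{for }R\leq1/2.
\end{equation}
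By \cite{AA} and the coarea formula, there is $R\in(\rho/2,\rho)$ such that $\partial B_R(p)$ avoids the singular set and meets $V$ transversally, with total multiplicity at most $C\Lambda$. The part of $V$ in $\overline B_R(p)$ is then a geodesic net with $n(\Gamma)\leq C\Lambda$. By \eqref{eq:local}, the ball $\overline B_{\rho/2}(p)$ contains at most $C^{d+\Lambda}$ singular points.

By the lower bound in \eqref{eq:ahlfors}, a $\rho/2$-separated subset of $\operatorname{spt}V\cap B_{1/2}$ has at most $Cd\Lambda$ points. Summing over a maximal such subset and enlarging $C$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
\emph{The upper bound.} A point with $\mathbf f=0$ is a convex combination of nearby points on its edges, so it is not an extreme point of the convex hull of $\Gamma$. Hence $\Gamma$ lies in the convex hull of $\partial\Gamma$, which has at most $n$ points. We may therefore assume $2\leq d\leq n$. After a dilation $\Gamma\subset B$, and \eqref{eq:local} gives the bound.

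\smallskip
\emph{A model graph.} Fix $k\geq1$ and use coordinates $(t,y)$ in $\R^2$. For $0\leq j\leq k$, let row $j$ consist of the points
\[
\big(i2^{-j},\ 4^{-j}-4^{-k}\big),\qquad i\in\mathbb Z.
\]
For $j<k$, join each point of row $j$ to the six points of row $j+1$ whose $t$-coordinate differs from its own by
\[
\pm m\,2^{-j-1},\qquad m\in\{3,4,12\}.
\]
These edges have slopes $\pm\lambda_j/m$, where $\lambda_j=3\cdot2^{-j-1}$. Finally, add the mirror image of this graph in the line $y=0$, which contains row $k$.

Consider a point of row $j+1$. If its index $i$ is odd, it has two upward edges, both with $m=3$. If $i$ is even, it has four upward edges, two with $m=4$ and two with $m=12$. Since
\[
\frac13=\frac14+\frac1{12},
\]
the absolute slopes of the upward edges add up to $2\lambda_j/3$ in both cases. If $j+1<k$, those of the downward edges add up to
\[
2\lambda_{j+1}\Big(\frac13+\frac14+\frac1{12}\Big)=\frac{2\lambda_j}3.
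\]
If $j+1=k$, the same holds by symmetry. Thus, at every point outside row $0$ and its mirror image:
\begin{itemize}
\item[(1)] the upward and downward edges have the same sum of absolute slopes;
\item[(2)] the edge directions are symmetric under reflection in the vertical line through the point, and at least two backward edges have different slopes.
\end{itemize}

Restrict the graph to the strip $\delta\leq t\leq1-\delta$. Here $0<\delta<2^{-k-1}$ is chosen so that no two edges meet on the two bounding lines. The strip contains no point of row $0$ or of its mirror image. Between consecutive rows, each bounding line crosses exactly $m$ edges of type $m$, so $19$ edges in all. Hence the two lines cut the graph in $76k$ points, which we call \emph{fixed}. The points of the rows inside the strip are called \emph{free}. There are $2^k-1$ free points in row $k$ alone.

\smallskip
\emph{From the model to a net.} Let the free points vary near their model positions, keeping the same abstract graph. For an edge, let $(\Delta t,\Delta y)$ be the difference of its endpoints, with $\Delta t>0$. Define
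\[
\mathcal L_\varepsilon:=\sum_{\text{edges}}\frac{\Delta y^2}{\sqrt{\Delta t^2+\varepsilon^2\Delta y^2}+\Delta t}.
\]
This is smooth in $\varepsilon$ and in the free points, and
\[
\varepsilon^2\mathcal L_\varepsilon=\sum\sqrt{\Delta t^2+\varepsilon^2\Delta y^2}-\sum\Delta t .
\]
The last sum is constant, because each free point has as many forward as backward edges. For $\varepsilon>0$, a critical point of $\mathcal L_\varepsilon$ is therefore mapped by $(t,y)\mapsto(t,\varepsilon y)$ to a critical point of length.

The model is a critical point of $\mathcal L_0=\sum\Delta y^2/(2\Delta t)$. Indeed, the derivatives in $y$ vanish by (1), and those in $t$ vanish by (2). If $\mu$ denotes the slope of an edge, the Hessian of $\mathcal L_0$ on a variation $(t',y')$ is
\[
\sum_{\text{edges}}\frac{(\Delta y'-\mu\,\Delta t')^2}{\Delta t}.
\]
Suppose this vanishes on a nonzero variation. Among the free points which move, take one with the least $t$-coordinate. Its backward neighbors do not move, so its displacement is parallel to each of its backward edges. This is impossible by (2). Hence the Hessian is positive definite. By the implicit function theorem, $\mathcal L_\varepsilon$ has a critical point which tends to the model as $\varepsilon\to0$.

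In the model, two edges which meet either have different slopes or leave a common endpoint in opposite directions. So for small $\varepsilon>0$ no two edges overlap in a segment. After subdividing the edges at their crossing points, we obtain a geodesic net of multiplicity one with $76k$ boundary points of degree one. The free points of row $k$ give $2^k-1$ distinct vertices. Taking $k=\lfloor n/76\rfloor$ finishes the proof, the case $k=0$ being trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:discrete}]
(i) Fix $L>0$ and rescale $X$ so that Theorem~\ref{thm:main} applies. Nets of length at most $L$ have a bounded number of vertices, and by \eqref{eq:ahlfors} they have bounded degrees and multiplicities. After subdividing into edges of length at most $1/2$, they are therefore realizations of finitely many abstract weighted graphs.

Fix one such graph and orient its edges. Consider all tuples consisting of a point $x_a\in X$ for each endpoint $a$, together with a unit vector $v_e\in T_{x_a}X$ and a length $\ell_e\in[0,1/2]$ for each edge $e=(a,b)$. We require that $\gamma_e(\sigma)=\exp_{x_a}(\sigma v_e)$ satisfies $\gamma_e(\ell_e)=x_b$, and that the weighted tangent vectors balance at every endpoint. These tuples form a compact semianalytic set. Such a set has finitely many components, and two points of a component are joined by a continuous path which is $C^1$ away from finitely many parameter values \cite{BM}. Along such a path the first variation formula gives
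\[
\ell_e'=\langle x_b',\dot\gamma_e(\ell_e)\rangle-\langle x_a',v_e\rangle,
\]
also when $\ell_e=0$. By the balancing conditions, $\sum\theta_e\ell_e$ is constant on each component. Thus only finitely many lengths at most $L$ occur.

(ii) Let $\mathcal D$ be the set of densities at the origin of nonzero stationary integral $2$-dimensional cones in all Euclidean spaces. A cone of density $\Theta\leq\Lambda$ is the cone over a geodesic net $\Gamma$ of length $2\pi\Theta$ in a round sphere. As in the proof of Theorem~\ref{thm:main}, we can cover $\Gamma$ by at most $C\Lambda$ balls of radius less than $1/2$, whose boundaries each meet $\Gamma$ in at most $C\Lambda$ points. Central projection takes geodesics to segments. So, by the convex hull argument above, the part of $\Gamma$ in each ball lies in the linear span of these points. Hence $\Gamma$ lies in a great sphere of dimension at most $C\Lambda^2$. By (i), the set $\mathcal D\cap[1,\Lambda]$ is finite.

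Finally, Almgren's stratification theorem \cite{White} states that, outside a set of Hausdorff dimension at most $k-3$, some tangent cone of $V$ is the product of $\R^{k-2}$ with a $2$-dimensional cone. When $k=2$ this holds at every point. At such a point the density of $V$ lies in $\mathcal D$.
\end{proof}

\appendix

\section{Bundle Decomposition}\label{app}

In this appendix $\Gamma\subset B$ is a geodesic net with $n(\Gamma)\leq n$ and $n\geq2$. The \emph{opening} of a vertex $z$ is
\[
\alpha(z):=\max|v\wedge v'|,
\]
where $v,v'$ range over the unit tangents of the edges at $z$.

\subsection{Interaction Estimate}

\begin{prop}\label{prop:interaction}
We have $\sum_z\alpha(z)\leq Cd^2n^3$.
\end{prop}
\begin{proof}
Fix two height functions $u_1,u_2$. For a tangent vector $v$ write $\bar v=(du_1(v),du_2(v))\in\R^2$. We will show that
\begin{equation}\label{eq:planar}
\sum_z\max_{v,v'}|\bar v\wedge\bar v'|\leq Cn^3.
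\end{equation}
This suffices. Indeed, take the height functions associated with an orthonormal basis of $T_pX$. By \eqref{eq:height}, their differentials define at each point of $B$ a linear map to $\R^d$ whose singular values are at least $9/10$. Summing \eqref{eq:planar} over all pairs of these functions gives the proposition.

\smallskip
\emph{Step 1: an integral bound.} Let $\phi:\R\to(0,1)$ be the distribution function of a centered Gaussian of variance $\varepsilon^2$. For $(x,x')\in\Gamma\times\Gamma$, put
\[
a=u_1(x)-u_1(x'),\qquad b=u_2(x)-u_2(x'),\qquad G=\phi'(a)\phi(b).
\]
Write $v_j=\dot u_j(x)$, $v_j'=\dot u_j(x')$ and $\Omega=v_1v_2'-v_2v_1'$. Let $\partial$ and $\partial'$ be the arclength derivatives in $x$ and $x'$. Then
\[
v_1'\,\partial G+v_1\,\partial'G=-\Omega\,\phi'(a)\phi'(b),
\]
and so
\begin{equation}\label{eq:double}
\iint\Omega^2\phi'(a)\phi'(b)=-\iint\Omega\,v_1'\,\partial G-\iint\Omega\,v_1\,\partial'G .
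\end{equation}
None of these integrands depends on the orientations of the edges.

Define smooth functions on $B$ by $H_j(x)=\int_\Gamma G\,v_1'v_j'\,dx'$. The first integral on the right of \eqref{eq:double} equals
\[
\int_\Gamma\big(\dot u_1\dot H_2-\dot u_2\dot H_1\big).
\]
Applying \eqref{eq:parts} in the variable $x'$, with $\chi=\phi(a)$ and with $\chi=\phi(b)$, gives
\[
\int_\Gamma\phi'(a)(v_1')^2\,dx'\leq4n,\qquad\int_\Gamma\phi'(b)(v_2')^2\,dx'\leq4n.
\]
In particular $|H_1|\leq4n$. Applying \eqref{eq:parts} with $\chi=\phi(a)\phi(b)$ and $u=u_2$ gives
\[
\Big|H_2+\int_\Gamma\phi(a)\phi'(b)(v_2')^2\,dx'\Big|\leq4n,
\]
so $|H_2|\leq8n$. By \eqref{eq:parts} once more, the first integral on the right of \eqref{eq:double} is at most $48n^2$ in absolute value. The second is estimated in the same way, with $x$ and $x'$ exchanged. Hence
\begin{equation}\label{eq:glimm}
\iint\Omega^2\phi'(a)\phi'(b)\leq96n^2.
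\end{equation}

\emph{Step 2: the contribution of a vertex.} Let $v,v'$ be the unit tangents of two edges leaving $z$. Suppose $\bar v,\bar v'$ are linearly independent and make an angle $\beta$. Let $\gamma$ be the standard Gaussian density on $\R^2$. Rescale arclength by $\varepsilon$ and let $\varepsilon\to0$. By Fatou's lemma, the parts of these two edges in any fixed neighborhood of $z$ contribute to \eqref{eq:glimm}, in the lower limit, at least
\[
|\bar v\wedge\bar v'|^2\int_0^\infty\!\!\int_0^\infty\gamma(\sigma\bar v-\sigma'\bar v')\,d\sigma\,d\sigma'=|\bar v\wedge\bar v'|\,\frac{\pi-\beta}{2\pi}.
\]
Using disjoint neighborhoods for different vertices, we conclude that
\begin{equation}\label{eq:acute}
\sum_z\max\big\{|\bar v\wedge\bar v'|:\beta\leq3\pi/4\big\}\leq Cn^2,
\end{equation}
where an empty maximum is $0$.

\smallskip
\emph{Step 3: removing the restriction on the angle.} Let $\bar v,\bar v'$ attain the unrestricted maximum $\mu>0$ at $z$, labeled so that $|\bar v|\leq|\bar v'|$. The projected tangents at $z$ sum to zero with multiplicity, and their total multiplicity is at most $n$. So there is an edge at $z$ whose projected tangent $\bar v''$ lies on the opposite side of the line $\R\bar v$ from $\bar v'$ and satisfies $|\bar v\wedge\bar v''|\geq\mu/n$.

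If $\bar v'$ or $\bar v''$ makes an angle at most $3\pi/4$ with $\bar v$, then the restricted maximum at $z$ is at least $\mu/n$. Otherwise both lie within $\pi/4$ of $-\bar v$, on opposite sides. The angle between them is then less than $\pi/2$, and is at least the angle between $\bar v''$ and $-\bar v$. Since $|\bar v'|\geq|\bar v|$, this gives
\[
|\bar v'\wedge\bar v''|\geq|\bar v\wedge\bar v''|\geq\mu/n.
\]
In either case the restricted maximum is at least $\mu/n$, and \eqref{eq:acute} implies \eqref{eq:planar}.
\end{proof}

\subsection{Construction of the Bundles}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Choose a $1/10$-dense set $\mathcal E$ in the unit sphere of $T_pX$ with at most $21^d$ elements. By \eqref{eq:height}, every unit tangent vector $v$ at a point of $B$ satisfies
\begin{equation}\label{eq:dense}
du_e(v)\geq0.98\qquad\text{for some }e\in\mathcal E.
\end{equation}

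Fix $e\in\mathcal E$, put $t=u_e$, and consider the function $\psi=|\dot t|$ on the edges of $\Gamma$. Its total variation along the edges is at most $3n$, by \eqref{eq:height} and Lemma~\ref{lem:basic}. At a vertex $z$, its limits along the various edges span a closed interval $I_z$ of length at most $2\alpha(z)$. Averaging over $c$ and using Proposition~\ref{prop:interaction}, we find $c\in(0.9,0.95)$ such that
\[
\#\{\text{points of edges with }\psi=c\}+\#\{z:c\in I_z\}\leq Cd^2n^3.
\]
Let $S$ consist of the points counted here, the points of $\partial\Gamma$, and the vertices with $\alpha\geq1/n$. By Proposition~\ref{prop:interaction} again, $\#S\leq Cd^2n^4$.

Let $\Gamma_e$ be the closure of $\{\psi>c\}$. It is a finite union of geodesic segments, on each of which $t$ is strictly monotone. Let $z\in\Gamma_e\setminus S$. Then $\Gamma_e$ contains a neighborhood of $z$ in $\Gamma$, and $\psi>c$ on every edge at $z$.

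We claim that the total multiplicities $k_+$ and $k_-$ of the edges leaving $z$ with $\dot t>0$ and with $\dot t<0$ are equal. This is clear unless $z$ is a vertex. In that case fix a unit tangent $v_0$ at $z$ with $dt(v_0)>0$. Since $\psi>0.9$, for every unit tangent $v$ at $z$ the number $\langle v,v_0\rangle$ has the sign of $dt(v)$. Its absolute value is at least $1-\alpha(z)^2$. Pairing the equation $\mathbf f(z)=0$ with $v_0$, we obtain
\[
|k_+-k_-|\leq n\,\alpha(z)^2<1,
\]
which proves the claim.

It follows that the maximum and minimum of $t$ on $\Gamma_e$ are attained at points of $S$. Let $a<b$ be consecutive values of $t$ on $S$. By the claim, the part of $\Gamma_e$ in $\{a<t<b\}$, counted with multiplicity, is a sum of $Q$ piecewise geodesic curves running from $\{t=a\}$ to $\{t=b\}$. If $Q\geq1$, their closures form a bundle. To bound its weight, apply \eqref{eq:parts} with $u=t$ and $\chi=\phi(t)$, where $\phi$ is nondecreasing and rises from $0$ to $1$ within $(a,b)$. This gives $\frac9{10}Q\leq4n$, so $Q\leq5n$.

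As $e$ ranges over $\mathcal E$, we obtain at most $21^d\cdot Cd^2n^4\leq C^dn^4$ bundles. Let $z$ be a vertex of $\Gamma$. By \eqref{eq:dense}, $z\in\Gamma_e$ for some $e$. If $t(z)\in t(S)$, then $z$ is an endpoint of a strand of one of these bundles. Otherwise all the edges at $z$ belong to a single bundle, and they are not all parallel. In both cases $z$ is a node.
\end{proof}

\subsection*{Note on the References}
References other than \cite{Lihn}, including the bound attributed to \cite{Frolov}, are cited from memory. Apart from the standard comparison and monotonicity formulas, the proofs use only the statements quoted above from \cite{AA}, \cite{BM} and \cite{White}. The last two enter only in Corollary~\ref{cor:discrete}.

\end{document}
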